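\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\js}{\langle\sigma\rangle}

\begin{document}

\title{Manifolds of positive Ricci curvature with critical diameter growth
and the sharp form of the Abresch--Gromoll theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge4$ we construct a complete $n$-manifold with positive Ricci curvature, bounded
sectional curvature, diameter growth $O(t^{1/(n-1)})$ and infinite topological type. Conversely,
nonnegative Ricci curvature, a lower sectional curvature bound and diameter growth $o(t^{1/(n-1)})$
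imply finite topological type. So the exponent $1/n$ in the theorem of Abresch and Gromoll \cite{AG}
can be raised to $1/(n-1)$ and no further.
\end{abstract}

\section{Introduction}

This paper determines the critical exponent in the finiteness theorem of Abresch and Gromoll
\cite{AG}. Their theorem says that a complete $n$-manifold with $\Ric\ge0$, sectional curvature
bounded below and diameter growth $o(t^{1/n})$ has finite topological type. It leaves open the
problem of {\it how fast the diameter may grow before the conclusion fails}.

We need a little notation. For a complete noncompact manifold $M^n$ with base point $p$, write
$r(x)=d(p,x)$ and $V(t)=\vol B(p,t)$. The distance spheres are $S(p,t)$, and $K$ is the sectional
curvature. Put
$$
D(t)=\sup\{\diam\partial U:\ U\text{ is an unbounded component of }M\setminus\overline{B(p,t)}\},
$$
with diameters measured in $M$. When $\Ric\ge0$ these boundaries are connected \cite{AG}, so $D(t)$
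is at most the diameter growth functions used in \cite{AG,JY2}. Those functions are in turn at most
$\diam S(p,t)$ for large $t$, if the latter is $o(t)$. Our results therefore hold with any of these
definitions. {\it Finite topological type} means that $M$ is, up to homeomorphism, the interior of
some compact manifold with boundary.

\begin{theorem}\label{ex}
For every $n\ge4$ there is a complete Riemannian $n$-manifold $M$ with $\Ric>0$, $|K|\le1$,
$\inf_x\vol B(x,1)>0$ and $b_2(M)=\infty$, such that
$$
\diam S(p,t)=O\big(t^{\frac1{n-1}}\big)\quad\text{and}\quad V(t)=O(t^2).
$$
\end{theorem}

\begin{theorem}\label{fin}
Given $n\ge3$ and $K_0>0$, there is $\epsilon_0>0$ with the following property. Let $0\le\alpha<1$,
and let $M^n$ be complete and noncompact with $\Ric\ge0$ and $K\ge-K_0(1+r)^{-2\alpha}$. If
$$
\limsup_{t\to\infty}\ D(t)\,t^{-\frac{(n-2)\alpha+1}{n-1}}<\epsilon_0,
$$
then $M$ has finite topological type.
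\end{theorem}

Theorem \ref{ex} and the case $\alpha=0$ of Theorem \ref{fin} solve the problem for all $n\ge4$,
including at the critical rate. In dimension three $\Ric\ge0$ alone gives finite topological type
\cite{L}. The same method shows that the critical exponent for volume growth is $2$.

\begin{theorem}\label{volume}
Let $M^n$, $n\ge3$, be complete and noncompact with $\Ric\ge0$, $K\ge-K_0$ and
$\inf_x\vol B(x,1)>0$. If $V(t)=o(t^2/\log t)$, then $M$ has finite topological type.
\end{theorem}

Sha and Yang \cite{ShY} found the first manifolds with $\Ric>0$ and infinite topological type. Their
examples have a lower sectional curvature bound, and their diameter grows like $t^{2/3}$. Menguy
\cite{M}, building on Perelman \cite{P}, reached bounded diameter growth by giving up the sectional
curvature bound. Jiang \cite{J} kept the bound and obtained volume growth arbitrarily close to
quadratic. That paper asks whether at most quadratic growth forces finite topological type, and
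Theorem \ref{ex} shows that it does not. We know of no earlier example showing that the diameter
exponent has to tend to zero as $n\to\infty$.

On the positive side, Jiang and Yang \cite{JY1} extended the Abresch--Gromoll theorem to decaying
curvature bounds, with exponent $\frac{(n-1)\alpha+1}{n}$. Theorem \ref{fin} improves this for every
$\alpha<1$. Shen and Wei \cite{SW} proved Theorem \ref{volume} under the hypothesis
$V(t)=o(t^{1+1/n})$. Sha and Shen \cite{SS} allowed $V(t)=o(t^2)$, but required the lower curvature
bound to decay quadratically. See \cite{ShS} for a survey. We do not prove that Theorem \ref{fin} is
sharp for $\alpha>0$, and we do not know whether the logarithm in Theorem \ref{volume} is needed.

We end with the ideas behind the proofs. The construction shares some features with the counterexample
of Jiang and Yang \cite{JY2} to a question of Sha and Shen. They let the sectional curvature bound
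dictate the size of the surgeries, and they place the surgeries along a geometric sequence of radii.
The resulting loss of radial Ricci curvature is covered by the concavity of a sphere factor whose
radius is a small power of $t$. The directions along that sphere are protected by its own curvature.

Here the slowly growing sphere is the whole cross-section, of radius $u(t)$, and the surgeries have
unit size. By concentrating the concavity of $u$ in a shell of unit width we get radial Ricci
curvature of order $1/t$ there. This is far too little for a surgery, but its integral over the shell
is of order $u^{n-1}/t$. The new step is to move a fixed part of this integral into a unit ball, by
multiplying $dt^2$ by a factor built from a Green's function of the cross-section. So
$u^{n-1}\approx t$ is enough. A second power-law warping makes a circle factor short, and we perform
surgery on this circle with a Schwarzschild metric, as Anderson did in \cite{An} (see also
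\cite{ShY2}).

The finiteness theorems reverse this count. In the spirit of Cheeger--Colding \cite{CC} and
Colding--Naber \cite{CN}, we smooth a Busemann function by the heat flow and bound the $L^2$ norm of
its Hessian. Below the critical growth, this norm is too small for the gradient to degenerate on any
unit ball.

\section{Construction of the manifolds}

In \S\S2--3 we fix $n\ge4$ and set $m=n-2$, $a=\frac1{n-1}$ and $\js=\sqrt{1+\sigma^2}$. Write the
points of $\mathbb R^n=\mathbb R\times\mathbb R^{m+1}$ as $(t\cos x,\ t\sin x\cdot\omega)$, with
$t\ge0$, $x\in[0,\pi]$ and $\omega\in S^m$. Rotation of the last two coordinates gives
$$
g_{S^m}=g_++w^2d\theta^2,\qquad\theta\in\mathbb R/2\pi\mathbb Z,
$$
where $g_+$ is the round metric on the hemisphere $S^{m-1}_+$ and $w\in[0,1]$ is its height function.
We start from $Q=(\mathbb R^n,\tilde g)$, where
$$
\tilde g=N^2(t,x)dt^2+u^2(t)dx^2+f^2(t,x)g_++\psi^2d\theta^2 .
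$$
This is a modification of the simpler metric
$$
g=N^2(t,x)dt^2+u^2(t)dx^2+f^2(t,x)g_{S^m}.
$$
The manifold $M$ is obtained by replacing infinitely many regions $\Omega_i\times S^1\subset Q$ by
copies of one block $P$.

The parameters $\epsilon,i_0,\gamma,z_0$ below are chosen in this order. The positive constants $c,C$
depend only on $n$ and on fixed cutoff functions, unless we say otherwise. We write $A\asymp B$ for
$cB\le A\le CB$.

\subsection{Construction of $Q$}

\subsubsection{Construction of $u(t)$}

Let $t_i=e^{2i/(1-a)}$ for $i\ge1$. Fix a smooth nondecreasing function $H$ with $H=0$ on
$(-\infty,-3]$, $H=1$ on $[3,\infty)$ and $H'>0$ on $[-2,2]$. Define $u$ by
$$
u(0)=0,\qquad u'(t)=(1+t^2)^{-\frac{1-a}4}\exp\Big(-\sum_{i\ge1}H(t-t_i)\Big),
$$
and put $q=u'/u$. For $t\ge1$ the sum is $\frac{1-a}2\log t+O(1)$, so $u'\asymp t^{a-1}$. Also
$$
-\frac{u''}{u'}=\frac{(1-a)t}{2(1+t^2)}+\sum_iH'(t-t_i).
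$$

\noindent{\bf Conclusion:} Near $0$ the function $u$ is odd, with $u'(0)=1$ and $u'''(0)<0$. For
$t>0$ we have $0<u'<1$ and $u''<0$. Moreover,
\begin{equation}\label{u}
u\asymp t^a,\quad q\asymp t^{-1}\asymp u^{1-n}\quad(t\ge1),\qquad
-\frac{u''}u\asymp q\quad(|t-t_i|\le2).
\end{equation}

\subsubsection{Construction of $f(t,x)$}

Set
$$
\sigma=u(t)\sin x,\qquad\Phi(\sigma)=\tfrac12(\sigma+\operatorname{arsinh}\sigma),\qquad f=\Phi(\sigma).
$$
Then $\Phi'=\frac12(1+\js^{-1})$ and $\Phi''=-\frac12\sigma\js^{-3}$. Put $\beta=\sigma\Phi'/\Phi$
and $\Xi=-\Phi''/\Phi$.

\medskip\noindent{\bf Conclusion:} We have $\sigma/2\le f\le\sigma$ and
\begin{equation}\label{Phi}
\tfrac12\le\beta\le1,\qquad\tfrac12\js^{-3}\le\Xi\le\js^{-3},\qquad
\frac{1-\Phi'^2}{\Phi^2}\asymp\js^{-2}.
\end{equation}

\subsubsection{Construction of $N(t,x)$}

A subscript $s$ will denote the derivative $u^{-1}\partial_x$. Let
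$$
I(\sigma)=(\sigma/\js)^{m+1},\qquad J=I/\Phi^m .
$$
Then $I'=(m+1)\sigma^m\js^{-m-3}$. The function $J$ is smooth and odd, with
$0\le J\le C\sigma\js^{-m-1}$ and $|J^{(j)}|\le C\js^{-m-j}$ for $j\le2$.

Fix smooth cutoffs $\eta,\chi$ with values in $[0,1]$. We take $\eta=1$ on $[0,\pi/4]$, $\eta=0$ on
$[\pi/3,\pi]$, $\chi=1$ on $[-1,1]$, and $\chi$ supported in $(-2,2)$. With $\chi_i=\chi(t-t_i)$, set
$$
G(t,x)=u\int_x^\pi\eta(x')J(u\sin x')\,dx',\qquad N=1+\epsilon\sum_{i\ge i_0}\chi_iG .
$$
Thus $N=1$ outside the sets
$$
S_i=\{|t-t_i|\le2,\ x\le\pi/3\},\qquad i\ge i_0,
$$
and on these sets $\cos x\ge\frac12$.

Since $m\ge2$, the function $\js^{-m}$ is integrable. Substituting $\sigma=u\sin x'$ shows that $G$
is bounded, and so are its first two derivatives by $u\partial_u$ at fixed $x$. We also have
$G_s=-\eta J$, so
$$
-G_{ss}-m\frac{f_s}fG_s=f^{-m}(\eta I)_s=\frac{\eta I'\cos x}{f^m}+\frac{\eta'I}{uf^m}.
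$$
Where $\eta'\ne0$ we have $f\asymp u$. Hence the last term is $O(u^{1-n})$, which is $O(q)$ by
\eqref{u}. This is the step that fixes the exponent $a$.

\medskip\noindent{\bf Conclusion:} On $S_i$,
\begin{gather}
0\le G\le C,\quad|G_t|+|G_{tt}|\le Cq,\quad0\le-G_s\le C\sigma\js^{-3},\quad|G_{ss}|\le C\js^{-3},
\label{G1}\\
-G_{ss}-m\frac{f_s}fG_s\ge\eta\js^{-m-3}-Cq.\label{G2}
\end{gather}
We take $\epsilon$ small enough that $1\le N\le2$.

The metric $g$ is smooth on $\mathbb R^n$. Indeed, it differs from the smooth metric
$g_u=dt^2+u^2g_{S^{n-1}}$ by $(N^2-1)dt^2+(\Phi^2-\sigma^2)g_{S^m}$. Here $G$ is even in $x$ near
$x=0$, and $\Phi^2-\sigma^2$ is $\sigma^4$ times a smooth function of $\sigma^2$. Both $\sigma^2$ and
$\sigma^4g_{S^m}$ are smooth on $\mathbb R^n$.

\subsubsection{Construction of $\psi$}

In the metric $g$, the $\theta$-circles have radius $\phi=fw$. Fix a smooth convex function
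$k=k(f)>0$ that is constant near $0$ and equals $f$ for $f\ge1$. Then $k\ge f$ and $0\le k'\le1$, so
$z=\phi/k$ lies in $[0,1]$.

Given $\gamma\in(0,1)$, fix a smooth nonincreasing function $\tau_1$ that equals $1$ on $[0,\frac12]$
and $\gamma$ on $[1,\infty)$. For $z_0\in(0,\frac12)$, define $\Psi$ by
$$
\frac{z\Psi'(z)}{\Psi(z)}=\tau(z):=\tau_1(z/z_0),\qquad\Psi(z)=z\ \text{ near }0,
$$
and set $\psi=k\,\Psi(\phi/k)$. Note that $z^2\Psi''/\Psi=z\tau'+\tau^2-\tau\le0$.

\medskip\noindent{\bf Conclusion:} The function $\Psi$ is concave and $\gamma\le\tau\le1$. For
$z\ge z_0$ we have $\Psi(z)=\delta z^\gamma$, where $\delta\to0$ as $z_0\to0$. In particular,
$$
\delta\phi\le\psi\le\phi,\qquad\psi=\delta fw^\gamma\quad\text{on }\{f\ge1,\ w\ge\tfrac12\}.
$$
Since $\psi=\phi$ near $\{\phi=0\}$, the metric $\tilde g$ is smooth. It is bi-Lipschitz to $g_u$,
hence complete.

The curvature of $Q$ is computed in \S3, with the following outcome.

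\begin{proposition}\label{Q}
One can choose $\epsilon$, $i_0$ and $\gamma$ so that, for every $z_0\in(0,\frac12)$, the metric
$\tilde g$ has bounded sectional curvature and positive Ricci curvature. Moreover, its Ricci
curvature has a positive lower bound on
$$
\bigcup_{i\ge i_0}\{|t-t_i|\le1,\ x\le\pi/4,\ \sigma\le6\}.
$$
\end{proposition}

\subsection{Construction of $P$}

The block is given by the next lemma. It is a version of the surgeries in \cite{An,ShY2} in which the
circle need not be a geodesic.

\begin{lemma}\label{surgery}
Let $\Omega$ be an $(n-1)$-manifold, $o\in\Omega$, and suppose that
$g_0=g_\Omega+h^2d\vartheta^2$ has $\Ric>0$ on $\Omega\times\mathbb R$, where $h>0$ is a function on
$\Omega$ with $h(o)=1$. Let $P$ be obtained from $\Omega\times\mathbb R/L\mathbb Z$ by surgery on the
circle over $o$. For all sufficiently small $L$, the manifold $P$ has a metric with $\Ric>0$ that
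agrees with $g_0$ outside a compact set.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $g_0$, but not on $L$. Take normal coordinates at $o$, with
radial coordinate $\rho\le\rho_0$, and let $g_E$ be the flat product metric. Define $\mu$ by
$L=4\pi\mu/(n-3)$. The Riemannian Schwarzschild metric
$$
g_\mu=W^{-1}d\rho^2+\rho^2g_{S^{n-2}}+Wd\vartheta^2,\qquad W=1-(\mu/\rho)^{n-3},\quad\rho\ge\mu,
$$
is smooth and Ricci-flat on $\mathbb R^2\times S^{n-2}$, and $\rho$ is a smooth function there.

Write $g_0=g_E+e_1$ and $g_\mu=g_E+e_2$. In Cartesian coordinates, for $\rho\ge2\mu$ and $j\le2$,
$$
|\partial^je_1|\le C\rho^{1-j},\qquad|\partial^je_2|\le C\mu\rho^{-1-j}.
$$
Let $\zeta$ be a cutoff that is $0$ on $[1,2]$ and $1$ on $[3,\infty)$. On $\{\mu\le\rho\le\rho_0\}$
put $g'=g_\mu+\zeta(\rho/\mu)e_1$. This is a metric if $\rho_0$ is small. We claim that
\begin{equation}\label{err}
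\Ric_{g'}\ge-C\mu\rho^{-2}g'.
\end{equation}
For $\rho\le3\mu$, the metric $\mu^{-2}g'$ is within $C\mu$ of a fixed Ricci-flat metric in $C^2$,
which gives \eqref{err}. For $\rho\ge3\mu$, the difference $\Ric_{g'}-\Ric_{g_0}-\Ric_{g_\mu}$ is the
integral of $\partial_{\nu}\partial_{\nu'}\Ric(g_E+\nu e_1+\nu'e_2)$ over the unit square. Each term
of the integrand contains two derivatives in all, at least one factor $e_1$ and at least one factor
$e_2$. So it is $O(\mu\rho^{-2})$, and \eqref{err} follows.

We remove this error by a conformal change. For $g_\mu$, the Hessian of $\rho$ has eigenvalues $W'/2$
(twice) and $W/\rho$. Hence $\Hess\rho\ge0$ and $\Delta\rho=(n-3+W)/\rho$, while $|d\rho|^2=W$.
Therefore
$$
(n-2)\Hess\sqrt\rho+(\Delta\sqrt\rho)\,g_\mu\ \ge\ \tfrac14(n-3)(2-W)\rho^{-3/2}g_\mu
\ \ge\ \tfrac14\rho^{-3/2}g_\mu .
$$
The tensor $g'-g_\mu$ is $O(\rho)$ and has bounded covariant derivative. So passing to $g'$ changes
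the left side by $O(\rho^{-1/2})$. Fix $\rho_0$ so small that the inequality holds for $g'$ with
$\frac18$ in place of $\frac14$.

Let $U=\Lambda\sqrt{\mu\rho}$ and $g''=e^{-2U}g'$. Then
\begin{align*}
\Ric_{g''}&=\Ric_{g'}+(n-2)(\Hess U+dU^2)+\big(\Delta U-(n-2)|dU|^2\big)g'\\
&\ge\sqrt\mu\,\rho^{-3/2}\Big(\frac\Lambda8-C\sqrt{\mu/\rho}-C\Lambda^2\sqrt{\mu\rho}\Big)g'.
\end{align*}
This is positive if we first fix $\Lambda$ large and then take $\mu$ small. As $\mu\to0$, the metrics
$g''$ converge to $g_0$ in $C^2$ on $\{\rho_0/2\le\rho\le\rho_0\}$. Since $\Ric_{g_0}>0$, we can
interpolate there between $g''$ and $g_0$ with a fixed cutoff and keep $\Ric>0$.
\end{proof}

\subsection{Gluing the blocks into $Q$}

Near $t=t_i$ use the coordinates $t'=t-t_i$ and $y=u(t_i)x$. Let $\Omega_i$ be the region
corresponding to
$$
\Omega=\{|t'|<1,\ 3<y<5,\ w>\tfrac12\}.
$$
As $i\to\infty$, \eqref{u} gives $u/u(t_i)\to1$ and $\sigma\to y$ in $C^2(\overline\Omega)$.
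Dominated convergence gives $G\to\int_y^\infty J$. This convergence is also in $C^2$, by \eqref{G1}
and the formula $G_s=-\eta J$. Hence $\tilde g$ on $\Omega_i\times S^1$ converges in $C^2$ to
$$
g_\infty=\Big(1+\epsilon\int_y^\infty J\Big)^2dt'^2+dy^2+\Phi(y)^2g_+
+\delta^2\Phi(y)^2w^{2\gamma}d\theta^2 .
$$
By Proposition \ref{Q}, $g_\infty$ has positive Ricci curvature.

In the coordinate $\vartheta=\delta\Phi(4)\theta$, the metric $g_\infty$ does not depend on $\delta$,
and the circle has period $L=2\pi\delta\Phi(4)$. Fix $z_0$ so small that Lemma \ref{surgery} applies
at the point $o=\{t'=0,\ y=4,\ w=1\}$. We obtain a block $(P,g_P)$.

Choose a cutoff $\zeta$ on $\Omega$ that equals $1$ near $\partial\Omega$ and is supported where
$g_P=g_\infty$. For every large $i$, replace $\Omega_i\times S^1$ by $P$ with the metric
$$
g_P+\zeta\,(\tilde g-g_\infty).
$$
These metrics agree with $\tilde g$ near the boundary and converge to $g_P$ in $C^2$. So for large $i$
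they have $\Ric>0$ and uniformly bounded curvature. The resulting complete manifold is $M$.

The $i$-th circle is null-homotopic in the shell $\{|t-t_i|<2\}$. As $n\ge4$, surgery on it is a
connected sum, inside that shell, with an $S^{n-2}$-bundle over $S^2$. Thus $b_2(M)=\infty$.

\section{Positive Ricci curvature, bounded curvature and growth}

We now prove Proposition \ref{Q} and finish the proof of Theorem \ref{ex}. All computations are made
on $\{\phi>0\}$, and the bounds extend to $\mathbb R^n$ by continuity.

\subsection{The Ricci curvature of $g$}

The metric $g$ is a warped product with fibre $S^m$ over the surface $B$ with metric
$N^2dt^2+u^2dx^2$. Use the frame $T=N^{-1}\partial_t$, $X=u^{-1}\partial_x$ on $B$, and let $\Sigma$
be a unit vector tangent to $S^m$. Put
$$
\kappa_1=-\frac{u''}{uN^2}+\frac{qN_t}{N^3},\qquad\kappa_2=\frac{1-u'^2/N^2}{u^2}.
$$
The curvature tensor is determined by three quantities: the Gauss curvature $K_B$, the tensor
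$A=-\Hess_Bf/f$, and the curvature $K_S=(1-|\nabla f|^2)/f^2$ of planes tangent to $S^m$. We have
$$
\nabla_TT=-\frac{N_s}NX,\qquad\nabla_XT=\frac qNX,\qquad T\sigma=\frac{q\sigma}N,\qquad X\sigma=\cos x.
$$
From these we find
\begin{gather*}
K_B=\kappa_1-\frac{N_{ss}}N,\qquad K_S=\frac{1-\Phi'^2}{\Phi^2}+\beta^2\kappa_2,\\
A=\Xi\,d\sigma^2+\beta
\begin{pmatrix}\kappa_1-\dfrac{N_s\cos x}{N\sigma}&\dfrac{qN_s}{N^2}\\[3mm]
\dfrac{qN_s}{N^2}&\kappa_2\end{pmatrix}.
\end{gather*}
The Ricci tensor has no mixed terms between $B$ and $S^m$, and
$$
\Ric|_{TB}=K_B\,g_B+mA,\qquad\Ric(\Sigma,\Sigma)=\tr A+(m-1)K_S .
$$
Since $0<\kappa_2\le C\js^{-2}$, \eqref{Phi} gives $K_S\asymp\js^{-2}$.

\begin{lemma}\label{g}
For $\epsilon$ small and $i_0$ large, $g$ has bounded curvature and $\Ric>0$. Moreover:

{\rm(i)} $\Ric(\Sigma,\Sigma)\ge c\js^{-2}$;

{\rm(ii)} $A\le C\Ric$ and $df^2\le C\Ric$ on $TB$, at points where $\sigma\le6$;

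{\rm(iii)} $\Ric\ge c\epsilon$ on $\{|t-t_i|\le1,\ x\le\pi/4,\ \sigma\le6\}$ for $i\ge i_0$.
\end{lemma}

\begin{proof}
The quantities $K_B$, $A$ and $K_S$ are bounded by \eqref{u}--\eqref{G1}.

Outside the sets $S_i$ we have $N=1$. There $\kappa_1=-u''/u$ and $\kappa_2$ are positive, and both
have positive limits at $t=0$. Hence
$$
\Ric|_{TB}\ge A\ge\Xi\,d\sigma^2+\tfrac12\min(\kappa_1,\kappa_2)\,g_B .
$$
This gives $\Ric>0$, (i) and (ii) in that region.

On $S_i$ we have $|N_t|\le C\epsilon$, so $\kappa_1\asymp q$ by \eqref{u} if $\epsilon$ is small. As
$N_s\le0$, both diagonal entries of $A$ are positive, and (i) follows. Note that
$\beta\cos x/\sigma=f_s/f$. Using \eqref{Phi}--\eqref{G2} and decreasing $\epsilon$, we get
\begin{align*}
\Ric(T,T)&\ge\kappa_1-\frac{\epsilon\chi_i}N\Big(G_{ss}+m\frac{f_s}fG_s\Big)
\ge cq+\tfrac12\epsilon\chi_i\eta\js^{-m-3},\\
\Ric(X,X)&\ge m\,\Xi\cos^2x-\frac{|N_{ss}|}N\ge c\js^{-3},\\
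|\Ric(T,X)|&\le m\big(\Xi\,q\sigma+q|N_s|\big)\le Cq\js^{-2}.
\end{align*}
Thus $\Ric(T,X)^2\le Cq\,\Ric(T,T)\Ric(X,X)$. Since $q\to0$, for $i_0$ large the form $\Ric|_{TB}$ is
at least half of its diagonal part. In particular it is positive.

If also $\sigma\le6$, then $\eta=1$ for $i_0$ large, and
$$
\Ric|_{TB}\ge c\,\operatorname{diag}(q+\epsilon\chi_i,\ 1).
$$
This gives (iii). At such points $A(T,T)\le C(q+\epsilon\chi_i)$ and $|A(T,X)|+|Tf|\le Cq$, while
$A(X,X)$ and $Xf$ are bounded. This gives (ii).
\end{proof}

\subsection{The Ricci curvature of $\tilde g$}

Both $g$ and $\tilde g$ are warped products with circle fibre over $Y=B\times_fS^{m-1}_+$. Let
$\Theta$ be the unit vector along the circle. For the warping function $\psi$,
$$
\Ric|_{TY}=\Ric_Y-\frac{\Hess\psi}\psi,\qquad\Ric(\Theta,\Theta)=-\frac{\Delta\psi}\psi,
$$
and the mixed terms vanish. The same holds for $\phi$. Differentiating $\psi=k\Psi(\phi/k)$ twice on
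$Y$ gives
\begin{equation}\label{psi}
\frac{\Hess\psi}\psi=\frac{\Hess\phi}\phi+(1-\tau)E+\frac{\Psi''}\Psi\,dz^2,\qquad
E=\frac{\Hess k}k-\frac{\Hess\phi}\phi .
\end{equation}
The tensor $E$ does not depend on $\gamma$ or $z_0$. The form $-\Hess\phi/\phi$ is the curvature
$R_g(\cdot,\Theta,\Theta,\cdot)$, so it equals $A$ on $TB$ and $K_S$ along $S^{m-1}_+$. Hence $E$ is
block diagonal, with
$$
E|_{TB}=\Big(1-\frac{fk'}k\Big)A+\frac{k''}k\,df^2,\qquad
E(\Sigma,\Sigma)=K_S+\frac{k'|\nabla f|^2}{kf}.
$$
The first block is bounded and has nonnegative coefficients. It vanishes for $f\ge1$, in particular
for $\sigma\ge2$. The second is $O(\js^{-2})$, because $k'=0$ near $f=0$. By Lemma \ref{g},
$$
E\le C\Ric_g|_{TY},\qquad\tr E\le C\js^{-2}\le C\Ric_g(\Theta,\Theta).
$$
Fix $\gamma$ so close to $1$ that $(1-\gamma)C\le\frac12$ for these constants. Since
$0\le1-\tau\le1-\gamma$ and $\Psi''\le0$, \eqref{psi} yields
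$$
\Ric_{\tilde g}\ge\tfrac12\Ric_g
$$
in corresponding orthonormal frames, for every $z_0$. Together with Lemma \ref{g}, this proves the
Ricci bounds in Proposition \ref{Q}.

\subsection{Sectional curvature, diameter and volume}

From now on the constants may depend on all the parameters. The curvature tensor of $\tilde g$ is
determined by that of $Y$ and by $\Hess\psi/\psi$. The first is bounded, since $Y$ is totally geodesic
for $g$. The second is bounded by \eqref{psi}, since $E$, $dz$ and $\Psi''/\Psi$ are bounded. This
completes the proof of Proposition \ref{Q}. By \S2.3, $M$ has $\Ric>0$ and bounded curvature.

Let $p$ be the origin, and set $t=t_i$ on the $i$-th block. The blocks have uniformly bounded
diameter. Along the half-axis $x=\pi$ the coordinate $t$ is arclength, and for large $t$ every point
lies within $Cu(t)$ of the point of this half-axis with the same $t$. Outside the shells
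$|t-t_i|\le1$ we have $|\nabla t|\le1$, and there are $O(\log t)$ such shells below level $t$. Hence
$$
t-C\log t\le r\le t+Ct^a
$$
for large $t$. So $S(p,R)\subset\{|t-R|\le CR^a\}$, and $\diam S(p,R)\le CR^a$.

Outside the blocks the metric is bi-Lipschitz to $g_u$, and the blocks converge to a fixed one.
Therefore $\inf_x\vol B(x,1)>0$ and
$$
V(R)\le C\int_0^{2R}u^{n-1}dt+C\log R\le CR^2 .
$$
After a constant rescaling, Theorem \ref{ex} follows.

\section{Finite topological type}

The notation of \S\S2--3 is not used in this section, and $c,C$ depend only on $n$. Besides the
standard comparison theorems and the splitting theorem \cite{CG}, we use the following facts about
complete manifolds with $\Ric\ge0$.

\begin{itemize}
\item {\it Excess estimate} \cite{AG}. Let $y$ lie within $H$ of a minimal geodesic from $p$ to $p'$,
and suppose $2H\le s\le\min(d(y,p),d(y,p'))$. Then
$$d(p,y)+d(y,p')-d(p,p')\le8(H^n/s)^{1/(n-1)}.$$
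\item {\it Poincar\'e inequality} \cite{Bu}. On a ball $B$ of radius $\rho$, a Lipschitz function $F$
with mean $F_B$ satisfies $\int_B|F-F_B|\le C\rho\int_B|\nabla F|$.
\item {\it Li--Yau inequality} \cite{LY}. If $F\ge0$ solves the heat equation on $M\times(0,\infty)$,
then $s^{n/2}F(x,s)$ is nondecreasing in $s$.
\end{itemize}

If $M$ has two ends, it is the product of a line and a compact manifold. So we assume that it has one
end. Let $U_t$ be the unbounded component of $M\setminus\overline{B(p,t)}$. Fix a ray $\xi$ from $p$,
with Busemann function $b(x)=\lim_{t\to\infty}(t-d(x,\xi(t)))$. Then $b\le r$, $|\nabla b|=1$ almost
everywhere, and $\Delta b\ge0$ in the sense of distributions.

Every closed connected two-sided hypersurface separates $M$, and so bounds a compact domain.
Otherwise, cutting along it would produce an infinite cyclic cover with infinitely many ends, which
contradicts the splitting theorem.

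\subsection{Smoothing the Busemann function}

Let $h>0$ be a function such that, for large $t$,
\begin{equation}\label{h}
D(t)\le h(t),\qquad h\text{ is nondecreasing},\qquad h(2t)\le2h(t),\qquad h(t)=o(t).
\end{equation}
We call $x$ {\it far} if $r(x)$ is sufficiently large. The threshold may depend on $M$, on $h$ and on
constants already chosen. Once $x$ is fixed we write $r=r(x)$ and $h=h(r)$.

\begin{lemma}\label{thin}
Every far point $x$ satisfies $d(x,\xi(r))\le10h$. In particular $r-10h\le b(x)\le r$.
\end{lemma}

\begin{proof}
Let $t=\sup\{t':x\in U_{t'}\}\le r$ and $H=h(2t)$. The sets $M\setminus U_{t'}$ are compact, so $t$ is
large. Let $\omega$ be a unit speed minimal geodesic from $p$ to $x$. For $t'<t$, both $\omega(t')$
and $\xi(t')$ lie in $\partial U_{t'}$. Hence $d(\omega(t),\xi(t))\le H$.

Suppose that $r\ge t+2H$, and put $y=\omega(t+2H)$ and $t'=t+H/4$. Since $x\notin U_{t'}$, also
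$y\notin U_{t'}$. So a minimal geodesic from $y$ to $\xi(2t)$ meets $S(p,t')$, and
$d(y,\xi(2t))\ge t+\frac32H$. Thus $y$ has excess at least $3H$ with respect to $p$ and $\xi(2t)$.
But $y$ lies within $3H$ of $\xi(t)$, so its excess is at most $24H(3H/t)^{1/(n-1)}$. This is a
contradiction for large $t$. Therefore $r<t+2H$, and $d(x,\xi(r))\le5H\le10h$.
\end{proof}

\begin{lemma}\label{smooth}
There is a smooth function $\varphi$ on $M$ such that, at every far point $x$,
$$
|\varphi-r|\le Ch,\qquad|\nabla\varphi|\le1+\frac{Ch}r,\qquad|\Delta\varphi|\le\frac Cr,\qquad
\int_{B(x,r/4)}|\Hess\varphi|^2\le\frac{CV(r)}{r^2}.
$$
\end{lemma}

\begin{proof}
Let $P_s$ be the heat semigroup. Since $b$ is $1$-Lipschitz and subharmonic, we have
$|\nabla P_sb|\le1$, $P_sb\ge b$ and $\Delta P_sb\ge0$. Since $\Delta r^2\le2n$, we also have
$P_sb\le(P_sr^2)^{1/2}\le r+ns/r$.

Let $R=2^j$ be large, $s_j=Rh(R)$ and $\varphi_j=P_{s_j}b$. On $\mathcal A_j=\{R/8\le r\le8R\}$,
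Lemma \ref{thin} gives $|P_sb-r|\le Ch(R)$ for all $s\le2s_j$. The Li--Yau inequality for
$\Delta P_sb=\partial_sP_sb$ then gives
$$
0\le\Delta\varphi_j\le\frac{2^{n/2}}{s_j}\big(P_{2s_j}b-P_{s_j}b\big)\le\frac CR
\qquad\text{on }\mathcal A_j .
$$
Fix a smooth $\beta\ge0$ supported in $(\frac12,2)$ with $\sum_{j\in\mathbb Z}\beta(2^{-j}t)=1$ for
$t>0$. Let $\beta_j=\beta(2^{-j}\varphi_j)$ on $\mathcal A_j$, extended by zero. Then
$\sum\beta_j\to1$ at infinity. So the functions $\zeta_j=\beta_j/\sum_l\beta_l$ form a partition of
unity near infinity, with $|\nabla\zeta_j|\le C/r$ and $|\Delta\zeta_j|\le C/r^2$. Put
$\varphi=\sum\zeta_j\varphi_j$ there, and extend it smoothly to $M$. On overlaps
$|\varphi_j-\varphi_l|\le Ch$, and the three pointwise bounds follow.

Integrating Bochner's formula against the square of a Lipschitz cutoff $\zeta$ gives
$$
\int\zeta^2|\Hess\varphi|^2\le C\int\big(\zeta^2(\Delta\varphi)^2+|\nabla\zeta|^2|\nabla\varphi|^2\big).
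$$
Taking $\zeta=1$ on $B(x,r/4)$, with support in $B(x,r/2)$, we obtain the last bound.
\end{proof}

\subsection{The gradient on small balls}

For a far point $x$, write
$$
v(\rho)=\vol B(x,\rho),\qquad\mathcal G(\rho)=\frac1{v(\rho)}\int_{B(x,\rho)}|\nabla\varphi| .
$$

\begin{lemma}\label{scales}
Let $0<\rho\le r/8$ and $\rho_j=2^{-j}\rho$.

{\rm(i)} $\mathcal G(\rho)\ge1-Ch/\rho$.

{\rm(ii)} For every $k\ge0$,
$$
|\mathcal G(\rho_{k+1})-\mathcal G(\rho)|^2\le C\,\frac{V(r)}{r^2}\sum_{j=0}^k\frac{\rho_j^2}{v(\rho_j)}.
$$

{\rm(iii)} If every minimal geodesic of length $2r$ from $p$ meets $B(x,\rho)$, then
$v(\rho)\ge c\rho V(r)/r$. This applies whenever $\rho>20h$.
\end{lemma}

\begin{proof}
(i) Choose $C_1=C_1(n)$ so that $w=b-\varphi+C_1h$ lies in $[0,2C_1h]$ on $B(x,2\rho)$. Let $\zeta$ be
a cutoff supported in this ball, equal to $1$ on $B(x,\rho)$, with $|\nabla\zeta|\le2/\rho$. Testing
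$\Delta b\ge0$ with $\zeta w$ gives
$$
\int\zeta\,(1-|\nabla\varphi|)\le\int\zeta\,\langle\nabla w,\nabla b\rangle\le\int w|\nabla\zeta|
\le\frac{Ch}\rho\,v(\rho).
$$
Since $1-|\nabla\varphi|\ge-Ch/r$ on $B(x,2\rho)$, (i) follows.

(ii) Apply the Poincar\'e inequality to $|\nabla\varphi|$ on each ball $B(x,\rho_j)$ and sum. With
volume doubling, this gives
$$
|\mathcal G(\rho_{k+1})-\mathcal G(\rho)|\le C\int|\Hess\varphi|\,\mathcal K,\qquad
\mathcal K=\sum_{j=0}^k\frac{\rho_j}{v(\rho_j)}\mathbf 1_{B(x,\rho_j)} .
$$
The balls are nested, so
$$
\int\mathcal K^2\le2\sum_{j\le l\le k}\frac{\rho_j\rho_l}{v(\rho_j)}
\le4\sum_{j\le k}\frac{\rho_j^2}{v(\rho_j)}.
$$
Now use the Cauchy--Schwarz inequality and Lemma \ref{smooth}.

(iii) Each of these geodesics lies in $B(x,3\rho)$ at all times in $[r-\rho,r+\rho]$. By Bishop's
comparison, the polar volume density at those times is at least $c$ times its value at any time in
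$[2r,4r]$ before the cut point. Hence
$$
v(3\rho)\ge c\,\frac\rho r\vol\big(B(p,4r)\setminus B(p,2r)\big)
\ge c\,\frac\rho r\vol B(\xi(3r),r)\ge c\,\frac\rho rV(r).
$$
Volume doubling gives the claim. The last sentence follows from Lemma \ref{thin}.
\end{proof}

\subsection{A criterion for finite topological type}

Assume $K\ge-K_0(1+r)^{-2\alpha}$ with $0\le\alpha<1$, and put
$\ell=(1+r)^\alpha/(2\sqrt{K_0})$.

\begin{lemma}\label{crit}
There is $\eta=\eta(n)\in(0,\frac12)$ such that, if $\mathcal G(2\ell(x))\ge1-\eta$ at every far point
$x$, then $M$ has finite topological type.
\end{lemma}

\begin{proof}
Define
$$
F(x)=\min_{y\in M}\Big\{\varphi(y)+\frac{d(x,y)^2}{2\ell(y)}\Big\}.
$$
The function $\varphi$ is Lipschitz and $\ell$ grows sublinearly. So every minimizer $y$ has
$d(x,y)=O(\ell(x))$, and $F$ is continuous and proper.

Fix a far point $x$, and rescale distances and $\varphi$ so that $\ell(x)=1$. On a ball of any fixed
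radius about $x$ we then have
$$
K\ge-1,\qquad\ell=1+o(1),\qquad|\nabla\varphi|\le1+o(1),\qquad\Delta\varphi=o(1),
$$
where $o(1)$ refers to $x\to\infty$. Let $\theta>0$ be a small absolute constant.

For $|s|\le1$, the flow $\Gamma_s$ of $\nabla\varphi$ maps $B(x,\theta)$ into $B(x,1+2\theta)$ with
Jacobian between $\frac12$ and $2$. The mean of $\big|1-|\nabla\varphi|^2\big|$ on $B(x,2)$ is at most
$3\eta+o(1)$. By Bishop--Gromov, some $z\in B(x,\theta)$ therefore satisfies
$$
\int_{-1}^1\big|1-|\nabla\varphi|^2\big|(\Gamma_sz)\,ds\le C\theta^{-n}(\eta+o(1))\le\theta,
$$
provided that $\eta$ is small in terms of $n$ and $\theta$. The points $y_\pm=\Gamma_{\pm1}z$ then have
$$
d(x,y_\pm)\le1+2\theta,\qquad\pm(\varphi(y_\pm)-\varphi(x))\ge1-3\theta .
$$

Using $y_-$ as a competitor, we get $F(x)\le\varphi(x)-\frac12+O(\theta)$. If $y$ is a minimizer and
$d=d(x,y)$, then also $F(x)\ge\varphi(x)-d+\frac12d^2-o(1)$. Hence $d=1+O(\sqrt\theta)$ and
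$\varphi(y)\le\varphi(x)-1+O(\sqrt\theta)$. Consequently
$$
d(y,y_+)\ge2-O(\sqrt\theta).
$$
We apply Toponogov's theorem, for which only the curvature on a ball of fixed radius matters. If
$\theta$ is small, any minimal geodesics from $x$ to $y$ and to $y_+$ make an angle greater than
$2\pi/3$.

So there is a unit vector $W$ at $x$ with $\langle W,\dot\omega(0)\rangle<-\frac12$ for every unit
speed minimal geodesic $\omega$ from $x$ to a minimizer. By compactness, the same holds at nearby
points for a local extension of $W$. A partition of unity gives a smooth field $W$ near infinity with
this property and with $|W|\le1$.

Move $x$ backwards along $W$ while keeping a minimizer $y$ fixed. The first variation inequality
shows that the lower left derivative of $F$ along $W$ is at least $d(x,y)/2\ell(y)\ge\frac14$. Thus
$F$ increases at a definite rate along the flow of $W$. As in the isotopy lemma of Grove and Shiohama
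\cite{GS}, for large $\lambda$ the set $\{F\le\lambda\}$ is a compact topological manifold with
boundary, and the flow identifies $\{F\ge\lambda\}$ with $\{F=\lambda\}\times[0,\infty)$.
\end{proof}

\subsection{Proof of Theorem \ref{fin}}

The function $h(t)=\epsilon_0t^{\frac{(n-2)\alpha+1}{n-1}}$ satisfies \eqref{h}. Its exponent is larger
than $\alpha$, so $\ell=o(h)$. Choose $\Lambda=\Lambda(n)>20$ so large that Lemma \ref{scales}(i)
gives $\mathcal G(\rho)\ge1-\eta/2$ for $\Lambda h\le\rho\le r/8$.

At a far point $x$, take $\rho\in[\Lambda h,2\Lambda h)$ and $k\ge0$ with $\rho_{k+1}=2\ell(x)$.
Bishop--Gromov and Lemma \ref{scales}(iii) give
$$
v(\rho_j)\ge\Big(\frac{\rho_j}\rho\Big)^nv(\rho)\ge c\,\frac{\rho_j^n}{\rho^{n-1}}\,\frac{V(r)}r .
$$
Since $n\ge3$, Lemma \ref{scales}(ii) yields
$$
|\mathcal G(2\ell)-\mathcal G(\rho)|^2\le\frac{C\rho^{n-1}}r\sum_{j=0}^k\rho_j^{2-n}
\le\frac{Ch^{n-1}}{r\,\ell^{n-2}}\le CK_0^{\frac{n-2}2}\epsilon_0^{n-1}.
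$$
For $\epsilon_0=\epsilon_0(n,K_0)$ small, the right side is at most $\eta^2/4$. Then
$\mathcal G(2\ell)\ge1-\eta$, and Lemma \ref{crit} applies. \qed

\subsection{Proof of Theorem \ref{volume}}

Rescale so that $K_0=\frac14$; thus $\alpha=0$ and $\ell=1$. Let $v_0=\inf_x\vol B(x,1)>0$.

We first bound $D(t)$ as in \cite{SW}. The set $\partial U_t$ is connected, so it contains at least
$D(t)/2$ points at mutual distance at least $2$. The unit balls about them lie in
$B(p,t+1)\setminus B(p,t-1)$, which has volume at most $CV(t)/t$. Hence $D(t)\le CV(t)/(v_0t)$, and
\eqref{h} holds with $h(t)=t/\log t$.

The next lemma replaces the use of Bishop--Gromov in the previous proof.

\begin{lemma}\label{two}
If $x$ is far, $2\le\rho\le r/16$ and $\mathcal G(\rho)\ge\frac12$, then
$$
v(\rho)\ge c\min\{v_0\rho^2,\ \rho V(r)/r\}.
$$
\end{lemma}

\begin{proof}
Consider the components $S$ of regular level sets $\{\varphi=\lambda\}$ that meet $B(x,\rho)$. Each of
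them bounds a compact domain $\Omega_S$. Call $S$ {\it small} if $S\subset B(x,2\rho)$. By Lemma
\ref{thin}, every point outside $B(p,2r)$ can be joined to $\xi$, and then to infinity, without
meeting $B(x,2\rho)$. So $\Omega_S\subset B(p,2r)$ whenever $S$ is small.

If $p\in\Omega_S$ for some small $S$, then Lemma \ref{scales}(iii) applies to $B(x,2\rho)$ and we are
done. Assume that this never happens.

Let $S$ be small. On $S$ the distance to $p$ is within $Ch$ of $\lambda$, so $\Omega_S$ misses
$B(p,\lambda-Ch)$. Hence $b_0=\min_{\Omega_S}b\ge\lambda-Ch$, and $b-b_0\le Ch$ on $S$. On $\Omega_S$
we have $\operatorname{div}((b-b_0)\nabla b)\ge1$ weakly, so $\vol\Omega_S\le Ch\area S$. Therefore
$$
\int_S|\nabla\varphi|=\Big|\int_{\Omega_S}\Delta\varphi\Big|\le\frac{Ch}r\area S .
$$
By the coarea formula, the small components contribute at most $Chv(2\rho)/r\le v(\rho)/8$ to
$$
\int d\lambda\int_{\{\varphi=\lambda\}\cap B(x,\rho)}|\nabla\varphi|
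=\int_{B(x,\rho)}|\nabla\varphi|^2\ge\frac{v(\rho)}4 .
$$
With the cutoff $\zeta$ from the proof of Lemma \ref{scales}(i), each inner integral on the left is at
most
$$
\int_{\{\varphi<\lambda\}}\operatorname{div}(\zeta\nabla\varphi)\le Cv(\rho)/\rho .
$$
So the values $\lambda$ having a component that is not small form a set of measure at least $c\rho$.
Choose at least $c\rho$ of them, pairwise at least $5$ apart.

For each chosen value, such a component contains at least $\rho/2$ points of $\overline{B(x,2\rho)}$
at mutual distance at least $2$. Points on different chosen levels are more than $2$ apart, because
$|\nabla\varphi|\le2$. The unit balls about all these points are disjoint, so
$v(2\rho+1)\ge cv_0\rho^2$. Volume doubling completes the proof.
\end{proof}

Take $\Lambda$ as in \S4.4, and let $\rho\in[\Lambda h,2\Lambda h)$ be a power of $2$. Then
$\mathcal G(\rho)\ge1-\eta/2$. Suppose that $\rho_k\ge2$ and $\mathcal G(\rho_j)\ge\frac12$ for all
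$j\le k$. Lemmas \ref{scales}(ii) and \ref{two} give
$$
|\mathcal G(\rho_{k+1})-\mathcal G(\rho)|^2\le C\Big(\frac{V(r)\log r}{v_0r^2}+\frac\rho r\Big).
$$
The right side does not depend on $k$, and it tends to $0$ as $x\to\infty$. So at far points
$\mathcal G(\rho_{k+1})\ge1-\eta>\frac12$. By induction $\mathcal G(2)\ge1-\eta$ at every far point,
and Lemma \ref{crit} applies. \qed

\end{document}
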